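\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H^{N-1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Symmetry for measurable singular nonlinearities]{Radial symmetry for quasilinear elliptic equations with measurable singular nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, and let $g\ge0$ be any Borel function that is locally bounded in $(0,\infty)$. We prove that every positive solution of $-\Delta_pu=g(u)$ in a ball, vanishing on the boundary, is radial. No continuity of $g$ is required, its singularity at zero is arbitrary, and the energy of $u$ may be infinite. We also treat sign-changing nonlinearities and boundary blow-up, and we prove a Serrin type theorem for singular problems in arbitrary bounded domains. The proofs rest on a Heintze--Karcher inequality for the level sets of $u$ and on a sharp gradient bound.
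\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the symmetry of the solutions of
\begin{equation}\label{P}
\begin{cases}
-\Delta_pu=g(u)&\text{in }\Omega,\\
u>a&\text{in }\Omega,\\
u(x)\to a&\text{as }x\to\partial\Omega .
\end{cases}
\end{equation}
Here $\Omega\subset\R^N$ is a bounded domain, $N\ge2$, $1<p<\infty$ and $-\infty\le a<\infty$. The function $g:(a,\infty)\to\R$ is \emph{Borel measurable and bounded on compact sets}. A solution is a function $u\in C(\Omega)\cap W^{1,p}_{loc}(\Omega)$ that satisfies the equation against compactly supported test functions. For $a=0$ this is the singular Dirichlet problem, whose model is $g(s)=s^{-\gamma}+f(s)$. For $a=-\infty$ the function $-u$ is a large solution.

Let $p'=p/(p-1)$, and let $G$ be a primitive of $-g$. In the ball we assume that one of the following conditions holds.
\begin{itemize}
\item[$(H_1)$] $a>-\infty$, and $g$ is bounded below and integrable near $a$.
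\item[$(H_2)$] $G(s)\to+\infty$ as $s\downarrow a$, $G^{-1/p}$ is integrable near $a$, and $\int_s^{s_1}G^{1/p'}=o(G(s))$ as $s\downarrow a$, for some $s_1$ close to $a$.
\end{itemize}
If $a$ is finite, \emph{every} $g$ that is bounded below near $a$ satisfies $(H_1)$ or $(H_2)$. Indeed, if such a $g$ is not integrable, then $G\to+\infty$ and $G$ is monotone up to a bounded term. Condition $(H_2)$ also allows large oscillations, such as $g(s)=s^{-\gamma}+s^{-\beta}\sin(s^{-\beta})$ with $a=0$ and $\beta>\gamma>1$. If $a=-\infty$ and $g\ge0$ near $a$, then $(H_2)$ is the usual Keller--Osserman condition.

The starting point of the subject is the theorem of Gidas, Ni and Nirenberg \cite{GNN}, proved by the moving plane method \cite{Serrin} for $p=2$ and $g$ Lipschitz up to zero. For the $p$-Laplacian see \cite{DP,DS}. Canino, Grandinetti and Sciunzi \cite{CGS} treated $p=2$ and $g(s)=s^{-\gamma}+f(s)$, with $f$ positive, nondecreasing and locally Lipschitz. They moved planes on $u-u_0$, where $u_0$ solves the purely singular problem \cite{CaDe}. The assumptions were later relaxed in \cite{CMS,Bis}, and Esposito and Sciunzi \cite{ES} reached the $p$-Laplacian. These proofs need a Lipschitz condition on $g$ and use the monotonicity of the singular term.

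Nonlinearities that are not Lipschitz require other tools. Lions \cite{Lions} combined the Pohozaev identity with the isoperimetric inequality, and obtained radial symmetry for measurable $g\ge0$ when $N=p=2$. This was extended to $p=N$ by Kesavan and Pacella \cite{KP}, and to other exponents, with a further condition on $g$ when $p<N$, by Serra \cite{Serra}. Brock \cite{Brock} developed continuous Steiner symmetrization for the same purpose. These results concern solutions of finite energy.

Problem \eqref{P} lies outside both groups of results, for two reasons:
\begin{itemize}
\item[-] $g$ has no regularity and no monotonicity, so two solutions cannot be compared, either inside $\Omega$ or near $\partial\Omega$;
\item[-] the energy is in general infinite, already for $p=2$ and $g(s)=s^{-\gamma}$ with $\gamma\ge3$ \cite{LM}, and the boundary terms of the integral identities diverge.
\end{itemize}

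Solutions are of class $C^1$ in $\Omega$. Following \cite{Brock}, we call $u$ \emph{locally radial} if each component of $\{\nabla u\ne0\}$ is an annulus $\{r_1<|x-c|<r_2\}$, with $r_1\ge0$ and $B_{r_2}(c)\subset\Omega$, such that $u=\phi(|x-c|)$ with $\phi'<0$ in the annulus, and $u\ge\phi(r_1+)$ in $B_{r_1}(c)$. When $g$ changes sign and is not Lipschitz, nothing more can be expected: a solution may carry off-centre bumps on a plateau \cite{GNN,Brock}.

\begin{thm}\label{main}
Let $\Omega$ be a ball, let $g$ satisfy $(H_1)$ or $(H_2)$, and let $u$ be a solution of \eqref{P}. Then $u$ is locally radial. Moreover:
\begin{itemize}
\item[(i)] if $g\ge0$, then $u$ is radially symmetric, and $\partial u/\partial r<0$ wherever $u<\max u$;
\item[(ii)] if $p\le2$, and $g$ is locally Lipschitz in $(a,\infty)$ and nonnegative near $a$, then $u$ is radially symmetric, and $\partial u/\partial r<0$ away from the centre.
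\end{itemize}
\end{thm}

For $a=0$, part (i) has no hypothesis other than $g\ge0$. It extends the theorem of Lions to all $N$, all $p$ and all singularities at zero. The case $a=-\infty$, $p=2$ of part (ii) is Brezis's conjecture on large solutions in the form stated in \cite{CoDu}; see \cite{PV,CoDu,CEG} for earlier results on it.

The same method gives an overdetermined result. The normal derivative may be infinite, so Serrin's condition \cite{Serrin} is imposed on the level sets close to the boundary.

\begin{thm}\label{serrin}
Let $\Omega$ be any bounded domain, let $g\ge0$ near $a$, and let $u$ be a solution of \eqref{P}. Assume that
\[
\liminf_{x\to\partial\Omega}|\nabla u(x)|>0,\qquad \lim_{t\downarrow a}\ \osc_{\{u=t\}}|\nabla u|^p=0 .
\]
Then $\Omega$ is a ball and $u$ is locally radial.
\end{thm}

For results of this type with regular nonlinearities see \cite{GL,Brock}. We point out two things that are not proved here. Theorem \ref{main} concerns balls, whereas \cite{CGS,CMS,ES} cover smooth domains that are symmetric and strictly convex in one direction. Also, we do not know whether it holds for sign-changing $g$ that satisfy neither $(H_1)$ nor $(H_2)$.

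The proof is organized as follows.
\begin{itemize}
\item[(i)] In Section \ref{sHK} we attach to $u$ a monotone deficit $\cD(t)\ge0$, whose vanishing forces $u$ to be locally radial. We bound it by the difference of two averages of $|\nabla u|^p$ on $\{u=t\}$. The argument adapts to all the level sets at once the proof of the Heintze--Karcher inequality \cite{HK} by Montiel and Ros \cite{MR}. The Pohozaev identity takes the place of Minkowski's formula.
\item[(ii)] In Section \ref{sComp} we bound $|\nabla u|$ by the slope of a radial solution at the same level. This is an estimate of the kind due to Modica \cite{Mod}, Kr\"oger \cite{Kro} and Bakry--Qian \cite{BQ}. We prove it with a two-point function, in the spirit of \cite{AX}.
\item[(iii)] In Section \ref{sSym} we show that the deficit vanishes under $(H_2)$. Both averages diverge, but each of them determines how fast the level sets approach the sphere, and a positive deficit would make the two rates incompatible. Under $(H_1)$ the gradient is bounded, and we use Brock's theory instead.
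\item[(iv)] Theorems \ref{main} and \ref{serrin} are deduced in Section \ref{sProof}.
\end{itemize}

\section{Notations}

In this section and the next, $u$ solves \eqref{P} in an arbitrary bounded domain, and neither $(H_1)$ nor $(H_2)$ is assumed. By \cite{DiB,Tol} we have $u\in C^1(\Omega)$. We set
\[
M=\max u,\quad G(t)=\int_t^Mg,\quad w=|\nabla u|,\quad P=\frac{w^p}{p'}-G(u),\quad \Omega^*=\{w>0\}.
\]
For $a<t<M$ we write
\[
E_t=\{u>t\}\Subset\Omega,\qquad S_t=\{u=t\}\cap\Omega^* .
\]
Integrals over $S_t$ are taken with respect to $\cH$.

In $\Omega^*$ the equation is locally uniformly elliptic, with locally bounded right-hand side. Hence $u\in W^{2,q}_{loc}(\Omega^*)$ for every $q<\infty$, and $u$ is twice differentiable a.e.\ in $\Omega^*$. Let $n=\nabla u/w$ be the inner normal to the level sets. Let $\kappa_1,\dots,\kappa_{N-1}$ be their principal curvatures, positive for balls, and let $H=\sum\kappa_i=-\dive n$. The equation reads
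\begin{equation}\label{eqH}
g(u)=Hw^{p-1}-(p-1)w^{p-2}u_{nn}\qquad\text{a.e.\ in }\Omega^* .
\end{equation}

\begin{lem}\label{poh}
For a.e.\ $t\in(a,M)$,
\[
-\frac1N\int_{S_t}x\cdot n=|E_t|,\qquad
-\frac1N\int_{S_t}P\,x\cdot n=\int_{E_t}\Big(P-\frac{N-1}Nw^p\Big)dx .
\]
\end{lem}

\begin{proof}
Let $X\in C^1_c(\Omega;\R^N)$ and $u_s(x)=u(x+sX(x))$. Testing with $u_s-u$ and using convexity, we get
\[
\frac1p\int\big(|\nabla u_s|^p-|\nabla u|^p\big)\ge\int g(u)(u_s-u).
\]
Both sides vanish at $s=0$ and are differentiable there, the left one after a change of variables. So their derivatives agree. Since $g(u)\nabla u=-\nabla G(u)$ a.e., this gives
\[
\int w^{p-2}\nabla u\cdot DX\,\nabla u-\Big(\frac{w^p}p+G(u)\Big)\dive X=0 .
\]
For $X=\zeta(u)x$, with $\zeta\in C^1$ vanishing near $a$, we obtain
\[
\int\zeta(u)\big(NP-(N-1)w^p\big)+\int\zeta'(u)\,P\,x\cdot\nabla u=0 .
\]
The second identity follows by the coarea formula. The first follows in the same way from $\int\dive(\zeta(u)x)=0$.
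\end{proof}

\section{An inequality for the level sets}\label{sHK}

For $x\in\Omega^*$ let
\[
\rho(x)=\sup\{r\ge0:\ B_r(x+rn(x))\subset E_{u(x)}\}.
\]
At the points where $u$ is twice differentiable we put
\[
j(x,r)=\prod_i(1-r\kappa_i(x)),\qquad J(x)=\int_0^{\rho(x)}j(x,r)\,dr .
\]
Note that $\rho\kappa_i\le1$. If $H>0$, then $\rho\le(N-1)/H$, and $j\le(1-rH/(N-1))^{N-1}$ for $r\le\rho$ by the arithmetic--geometric mean inequality. Therefore, whatever the sign of $H$,
\begin{equation}\label{amgm}
HJ\le\frac{N-1}N,\quad\text{with equality only if }\kappa_1=\dots=\kappa_{N-1}=\frac1\rho .
\end{equation}

For $a<t<u(y)$ let $d(t,y)=\dist(y,\{u\le t\})$. We call \emph{feet} of $(t,y)$ the points of $\{u\le t\}$ nearest to $y$. Let $\cO$ be the set of pairs all of whose feet lie in $\Omega^*$, and let $\cO_y=\{t:(t,y)\in\cO\}$. We shall also use
\[
V_y(r)=\min_{\overline B_r(y)}u ,
\]
which is locally Lipschitz and nonincreasing, and satisfies $V_y(d(t,y))=t$.

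\begin{lem}\label{feet}
The set $\cO$ is open, and $\cO_y$ has full measure in $(a,u(y))$ for every $y$. Almost every $(t,y)$ has a unique foot $\pi(t,y)$. Write $W(t,y)$ for the value of $w$ at a foot. Then:
\begin{itemize}
\item[(a)] on $\cO_y$ the function $d(\cdot,y)$ is locally bi-Lipschitz, and $\partial_td=-1/W$ a.e.;
\item[(b)] if $t_1>a$ is the lower endpoint of a component of $\cO_y$, then the essential lower limit of $W(t,y)$ as $t\downarrow t_1$ is zero;
\item[(c)] for every Borel function $\varphi\ge0$ and every $t$,
\begin{equation}\label{area}
\int_{E_t}\int_t^{u(y)}\varphi\big(\pi(s,y),d(s,y)\big)\,ds\,dy=\int_{E_t\cap\Omega^*}w\int_0^{\rho(x)}\varphi(x,r)\,j(x,r)\,dr\,dx .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Let $x$ be a foot of $(t,y)$, $r=d(t,y)$ and $e=(x-y)/r$. Then $\nabla u(x)=-w(x)e$, and $V_y(r')\le u(y+r'e)$ with equality at $r'=r$. Hence $V_y'(r)=-w(x)$ whenever $V_y'(r)$ exists. If $w(x)=0$, the left derivative of $V_y$ at $r$ is zero. A locally Lipschitz function maps the points where its derivative is zero or undefined to a null set. So $\cO_y$ has full measure.

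If $(t,y)\in\cO$, then $u$ takes values below $t$ near each foot. So $d$ is continuous at $(t,y)$, and the feet of nearby pairs stay in a compact subset of $\Omega^*$. Thus $\cO$ is open. Moreover $V_y$ is locally the inverse of $d(\cdot,y)$, with derivative bounded away from zero, which gives (a). In (b) we have $t_1\notin\cO_y$ and $d(t,y)\uparrow d(t_1,y)$ as $t\downarrow t_1$. The claim follows because the left derivative of $V_y$ vanishes at $d(t_1,y)$.

The map $\Theta(x,r)=(u(x),x+rn(x))$ belongs to $W^{1,q}_{loc}(\Omega^*\times\R)$ with $q>N+1$. Hence it sends null sets to null sets and obeys the area formula \cite{MM}. Its Jacobian is $w|j|$. If $0<r<\rho(x)$, then $x$ is the only foot of $\Theta(x,r)$, so $\Theta$ is injective on this set. Every pair in $\cO$ is the image of a point with $0<r\le\rho(x)$, and the graph of $\rho$ is a null set. This proves the uniqueness of the foot a.e., and (c).
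\end{proof}

In particular, $u$ is twice differentiable and \eqref{eqH} holds at $\pi(t,y)$ for a.e.\ $(t,y)$. At such a point, and for $r>0$, we define
\[
m(x,r)=\inf_{\tau\perp n}\big[D^2u(r\tau-n,r\tau-n)+rw|\tau|^2\big],
\]
\[
\cR(x,r)=(p-1)w^{p-2}\min\{1,\,u_{nn}-m(x,r)\}.
\]
Taking $\tau=0$ shows that $\cR\ge0$. If $\cR(x,r)=0$, then $D^2u(n,\tau)=0$ for all $\tau\perp n$, that is, $\nabla w(x)$ is parallel to $n(x)$. In the next lemma $H$ and $\cR$ are evaluated at $x=\pi(t,y)$ and $r=d(t,y)$. Note that $H\le(N-1)/d$ there.

\begin{lem}\label{ode}
For a.e.\ $y\in\Omega$ we have
\begin{equation}\label{ode1}
-\partial_t\frac{W^p}{p'}\ge g-HW^{p-1}+\cR\qquad\text{in the sense of distributions in }\cO_y .
\end{equation}
Moreover, for a.e.\ $t$ and every $t_0\in(t,u(y))$,
\begin{align}
\frac{W(t,y)^p}{p'}&\ge\int_t^{t_0}\big(g-HW^{p-1}\big)ds,\label{ode2}\\
\frac{W(t,y)^p-w(y)^p}{p'}&\ge\int_t^{u(y)}\big(g-HW^{p-1}+\cR\big)ds.\label{ode3}
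\end{align}
\end{lem}

\begin{proof}
Let $x=\pi(t,y)$, $r=d(t,y)$ and $\tau\perp n=n(x)$. The points
\[
x_\pm=y+(r\pm h)\frac{-n\pm h\tau}{\sqrt{1+h^2|\tau|^2}}
=x\pm h(r\tau-n)+h^2\Big(\tau+\frac r2|\tau|^2n\Big)+O(h^3)
\]
satisfy $V_y(r\pm h)\le u(x_\pm)$. By Taylor's formula,
\[
\limsup_{h\to0}\frac{V_y(r+h)+V_y(r-h)-2V_y(r)}{h^2}\le m(x,r).
\]
Let $(t,y)$ vary in a compact subset of $\cO$, so that $x$ stays in a compact subset of $\Omega^*$. The choice $\tau=0$ and Morrey's inequality bound the quotient from above by $C\mathcal M(x)$, for all small $h$. Here $\mathcal M^{N+1}$ is the maximal function of $|D^2u|^{N+1}$, restricted to a neighbourhood of that compact set. Both $\mathcal M$ and $j$ belong locally to every $L^q$, $q<\infty$. So \eqref{area} shows that $\mathcal M\circ\pi$ is locally integrable in $\cO$.

By Fatou's lemma, for a.e.\ $y$,
\[
V_y''\le u_{nn}-\frac{\cR}{(p-1)W^{p-2}}
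\]
in the sense of distributions on $d(\cO_y,y)$, with a locally integrable right-hand side. Thus $W=-V_y'>0$ is, as a function of $r$, locally absolutely continuous up to a nondecreasing term. The chain rule and \eqref{eqH} give
\[
\frac d{dr}\frac{W^p}{p'}\ge-(p-1)W^{p-1}u_{nn}+W\cR=W\big(g-HW^{p-1}+\cR\big).
\]
Since $dt=-W\,dr$, this is \eqref{ode1}.

By \eqref{area} and \eqref{amgm},
\[
\int_{E_t}\int_t^{u(y)}H^+W^{p-1}\,ds\,dy=\int_{E_t\cap\Omega^*}H^+Jw^p<\infty .
\]
So for a.e.\ $y$ the integrands in \eqref{ode2} and \eqref{ode3} have integrable negative part. We integrate \eqref{ode1} over each component of $\cO_y\cap(t,t_0)$, or of $\cO_y\cap(t,u(y))$, and add. At the upper endpoints we use $W\ge0$. At the lower endpoints other than $t$ we use Lemma \ref{feet}(b). Finally, if $w(y)>0$, then $\cO_y$ contains the levels just below $u(y)$, and $W(s,y)\to w(y)$ as $s\uparrow u(y)$. This proves \eqref{ode2} and \eqref{ode3}.
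\end{proof}

We define the \emph{deficit}
\[
\cD(t)=\int_{E_t\cap\Omega^*}\Big[\Big(\frac{N-1}N-HJ\Big)w^p+w\int_0^{\rho}\cR\,j\,dr\Big]dx .
\]
By \eqref{amgm} the integrand is nonnegative. So $\cD$ is nonnegative and nonincreasing.

\begin{prop}\label{HK}
For a.e.\ $t\in(a,M)$,
\begin{equation}\label{HKineq}
p'\,\cD(t)\le\int_{E_t}W(t,y)^p\,dy+\frac1N\int_{S_t}w^p\,x\cdot n .
\end{equation}
\end{prop}

\begin{proof}
We have $\int_t^{u(y)}g=G(t)-G(u(y))$. Integrating \eqref{ode3} over $y\in E_t$ and using \eqref{area}, we get
\[
\int_{E_t}\Big(\frac{W^p}{p'}-G(t)\Big)dy\ge\int_{E_t}\Big(P-\frac{N-1}Nw^p\Big)dx+\cD(t).
\]
By Lemma \ref{poh}, the last integral equals $-\frac1{Np'}\int_{S_t}w^p\,x\cdot n-G(t)|E_t|$.
\end{proof}

\begin{prop}\label{rigid}
If $\cD\equiv0$, then $u$ is locally radial.
\end{prop}

\begin{proof}
Almost everywhere in $\Omega^*$ we have $\kappa_i=\kappa:=1/\rho\in(0,\infty)$ for all $i$, and $\nabla w$ is parallel to $n$. The latter means $\partial_nn=0$. Hence
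\[
Dn=-\kappa\,(I-n\otimes n)\qquad\text{a.e.\ in }\Omega^* .
\]
This matrix is symmetric. So near any point of $\Omega^*$ we can write $n=\nabla z$, and then $u=\psi(z)$, $w=\psi'(z)$ and $u_{nn}=\psi''(z)$. By \eqref{eqH}, $\kappa$ is a function of $z$. On almost every level set of $z$ the vector $n+\kappa x$ therefore has zero tangential derivatives, and the level set is a piece of a sphere with centre $c=x+\rho n$. Since $z\in C^1$ and $|\nabla z|=1$, the nearby level sets are parallel to this sphere. Thus $u$ is locally a decreasing function of $|x-c|$.

The centre $c$ is locally constant, hence constant on each component $A$ of $\Omega^*$. Consider a component of $A\cap\partial B_r(c)$. It is open in the sphere. It is also closed, because $u$ and $w$ are constant on it, with $u>a$ and $w>0$. So it is the whole sphere. It follows that $A$ is an annulus, on which $u=\phi(|x-c|)$ with $\phi'<0$. Finally $\rho(x)=|x-c|$ a.e.\ in $A$. Hence $B_r(c)\subset E_{\phi(r)}$ for a.e.\ radius $r$ of the annulus, which gives the remaining properties.
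\end{proof}

\section{Comparison principles}\label{sComp}

In this section and the next, $\Omega=B$ is the unit ball and $(H_1)$ or $(H_2)$ holds. Both conditions are preserved by scaling. We first construct radial solutions, described by their radius $v$ and their slope $\omega$ as functions of the level. It is useful to let the dimension vary.

\begin{lem}\label{profiles}
There is $\alpha>0$ such that, for $R\in[\frac12,2]$ and $k\in[0,N]$, the system
\begin{equation}\label{prof}
\frac{\omega(t)^p}{p'}=G(t)+\alpha-k\int_t^M\frac{\omega^{p-1}}v\,ds,\qquad v(t)=R-\int_a^t\frac{ds}\omega
\end{equation}
has a solution $(\omega_{R,k},v_{R,k})$ on $(a,M]$ with $\omega>0$ and $R-\frac14\le v\le R$. The function $v_{R,k}$ depends continuously on $(R,k)$ in the uniform norm, and is strictly increasing in $R$. Under $(H_1)$, $\omega$ is bounded. Under $(H_2)$,
\begin{equation}\label{stiff}
\omega(t)\to\infty\quad\text{and}\quad\int_t^M\omega^{p-1}=o\big(\omega(t)^p\big)\qquad\text{as }t\downarrow a .
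\end{equation}
\end{lem}

\begin{proof}
Let $\omega_0=(p'(G+\alpha))^{1/p}$ and $\varepsilon>0$. We claim that for $\alpha$ large
\begin{equation}\label{small}
\int_a^M\frac{ds}{\omega_0}\le\varepsilon,\qquad\int_t^M\omega_0^{p-1}\le\varepsilon\,\omega_0(t)^p\quad\text{for all }t .
\end{equation}
This is clear under $(H_1)$, where $G$ is bounded and $a$ is finite. Under $(H_2)$ the first inequality follows by dominated convergence. For the second, let $\eta>0$. Choose $t_0$ such that $\int_a^{t_0}G^{-1/p}\le\eta$, and $\int_t^{t_0}G^{1/p'}\le\eta G(t)$ for $t<t_0$. H\"older's inequality gives $t_0-t\le\eta G(t)^{1/p}$. Hence
\[
\int_t^{t_0}(G+\alpha)^{1/p'}\le\eta G(t)+\eta\,\alpha^{1/p'}G(t)^{1/p}\le2\eta\,(G(t)+\alpha).
\]
The interval $[t_0,M]$ contributes $O(\alpha^{1/p'})$. This proves \eqref{small}. For fixed $\alpha$, it also proves \eqref{stiff} with $\omega_0$ in place of $\omega$.

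Now write \eqref{prof} as a fixed point equation for $\theta=\omega/\omega_0$:
\[
\theta=\Big(1-p'k\,\omega_0^{-p}\int_t^M\frac{(\theta\omega_0)^{p-1}}v\,ds\Big)^{1/p},\qquad v=R-\int_a^t\frac{ds}{\theta\omega_0}.
\]
For small $\varepsilon$, by \eqref{small}, the right-hand side preserves the set of continuous functions with values in $[\frac12,1]$. It is $C\varepsilon$-Lipschitz with respect to $(\theta,R,k)$ in the uniform norm, where $C=C(N,p)$. The contraction principle gives a solution, and
\[
|v_{R,k}-v_{R',k'}-(R-R')|\le C\varepsilon^2\big(|R-R'|+|k-k'|\big).
\]
All the assertions follow.
\end{proof}

The function $z=v_{R,k}(u)$ is continuous in $\overline B$ and equals $R$ on $\partial B$. We have $\nabla z=-\nabla u/\omega(u)$, and $(p-1)\omega'=-g\,\omega^{1-p}+k/v$ a.e. Therefore
\begin{equation}\label{eqz}
\Delta_pz=\frac kz\,|\nabla z|^p+\frac{g(u)}{\omega(u)^{p-1}}\big(1-|\nabla z|^p\big)\qquad\text{a.e.\ in }\Omega^* .
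\end{equation}
The point is that $g$ disappears where $|\nabla z|=1$.

For a unit vector $e$ let $\cL_e=\Delta+(p-2)\partial_{ee}$. For a continuous $W^{2,1}$ function $\Psi$, we write $\cL_e\Psi(x_0)\simeq c$ if the mean of $|\cL_e\Psi-c|$ over $B_r(x_0)$ tends to zero with $r$.

\begin{lem}\label{touch}
If $e=\nabla z(x_0)$ is a unit vector, then $\cL_ez(x_0)\simeq k/z(x_0)$. If $\cL_e\Psi(x_0)\simeq c>0$, then $x_0$ is not a local maximum point of $\Psi$.
\end{lem}

\begin{proof}
Near $x_0$ we have $z\in W^{2,q}$ for all $q<\infty$, and so $z\in C^{1,1/2}$. Hence $|\Delta_pz-\cL_ez|\le Cr^{1/2}|D^2z|$ in $B_r(x_0)$. The mean of the right-hand side is $O(r^{1/2-N/q})$, which tends to zero if $q>2N$. The first claim now follows from \eqref{eqz}, since $g(u)$ is bounded near $x_0$.

For the second claim, a linear change of variables turns $\cL_e$ into $\Delta$. Then the spherical means of $\Psi$ around $x_0$ are strictly increasing for small radii.
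\end{proof}

From now on $\omega=\omega_{1,N-1}$ and $v=v_{1,N-1}$.

\begin{prop}[Gradient bound]\label{grad}
In $B$ we have $|x|\le v(u(x))$ and $w\le\omega(u)$.
\end{prop}

\begin{proof}
Write $z_{R,k}=v_{R,k}(u)$.

\emph{Step 1.} Let $k<N-1$. We claim that $z_{R,k}>|x|$ in $\overline B$ for all $R\in(1,2]$. This is true for $R=2$. If it fails, then for some $R>1$ the function $|x|-z_{R,k}$ has maximum zero, at some point $x_0$. Clearly $0<|x_0|<1$, so $\nabla z_{R,k}(x_0)=e:=x_0/|x_0|$. Then
\[
\cL_e\big(|x|-z_{R,k}\big)(x_0)\simeq\frac{N-1-k}{|x_0|}>0,
\]
against Lemma \ref{touch}. Letting $R\downarrow1$ and $k\uparrow N-1$, we get $|x|\le v(u(x))$.

\emph{Step 2.} Fix $R^*\in(\frac12,1)$. Let $k>N-1$ be so close to $N-1$ that $z_{1,k}(x)>|x|-(1-R^*)$ in $\overline B$. We claim that, for $\frac12\le R\le R^*$,
\begin{equation}\label{two}
z_{R,k}(y)-z_{1,k}(x)-|y-x|<0\qquad\text{for all }x,y\in\overline B .
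\end{equation}
This is true for $R=\frac12$. If it fails, then for some $R\le R^*$ the left-hand side has maximum zero, at some $(x,y)$. We have $x\ne y$ because $z_{R,k}<z_{1,k}$. We have $x\notin\partial B$ because $z_{R,k}<1$. Also $y\notin\partial B$, since otherwise the left-hand side is smaller than $R-|x|+(1-R^*)-(1-|x|)\le0$.

Put $\ell=|y-x|$, $e=(y-x)/\ell$ and $b=z_{1,k}(x)$. Then $z_{R,k}(y)=b+\ell$ and $\nabla z_{R,k}(y)=\nabla z_{1,k}(x)=e$. With $\mu=1+\ell/b$, the function
\[
\Psi(\xi)=z_{R,k}(y+\mu\xi)-z_{1,k}(x+\xi)-|\ell e+(\mu-1)\xi|
\]
has a maximum at $\xi=0$. But
\[
\cL_e\Psi(0)\simeq\frac{k\mu^2}{b+\ell}-\frac kb-\frac{(N-1)(\mu-1)^2}\ell=\frac{(k-N+1)\,\ell}{b^2}>0,
\]
against Lemma \ref{touch}. This proves \eqref{two}.

We take $R=R^*$, let $k\downarrow N-1$, and then let $R^*\uparrow1$. It follows that $v(u)$ is $1$-Lipschitz, that is, $w\le\omega(u)$.
\end{proof}

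\section{Symmetry}\label{sSym}

\begin{prop}\label{H2}
Under $(H_2)$ we have $\cD\equiv0$.
\end{prop}

\begin{proof}
We measure the distance of $u$ from the radial profile by
\[
Q(x)=\frac{\omega(u(x))^p-w(x)^p}{p'},\qquad q(t,y)=\frac{\omega(t)^p-W(t,y)^p}{p'},
\]
\[
\lambda(t,y)=v(t)-|y|-d(t,y).
\]
By Proposition \ref{grad} we have $Q,q\ge0$ and $\overline{E_t}\subset\overline B_{v(t)}$, hence also $\lambda\ge0$. Moreover $\lambda(t,y)\to0$ as $t\downarrow a$. If $0\in E_t$, the triangle inequality gives $\lambda(t,y)\le\lambda(t,0)=:\lambda_0(t)$. We set
\[
A(t)=\int_t^M\omega^{p-1},\qquad d\sigma=\frac{dt}{(p-1)\omega^{p+1}},\qquad\sigma(t)=\int_a^td\sigma .
\]
Since $\int_a^M\omega^{-1}<\infty$, \eqref{stiff} shows that $\sigma(t)$ and $\int_a^MA\,d\sigma$ are finite. By the convexity of $s\mapsto s^{-1/p}$,
\begin{equation}\label{convex}
\frac1\xi-\frac1\omega\ge\frac{\omega^p-\xi^p}{p'}\cdot\frac1{(p-1)\omega^{p+1}}\qquad\text{for }0<\xi\le\omega ,
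\end{equation}
and the ratio of the two sides tends to $1$ as $\xi/\omega\to1$.

\emph{Step 1: the gradient at the feet of interior points.} Let $0<\delta<1$, and let $t_0$ be such that $\overline B_{1-\delta/2}\subset E_{t_0}$. We subtract \eqref{ode2} from \eqref{prof}, using $H\le(N-1)/d$ and $W\le\omega$. For a.e.\ $y\in B_{1-\delta}$ and a.e.\ $t<t_0$ we get
\begin{equation}\label{qbound}
q(t,y)\le\omega(t_0)^p+(N-1)\int_t^{t_0}\omega^{p-1}\Big(\frac1{d(s,y)}-\frac1{v(s)}\Big)ds .
\end{equation}
Here $d\ge\delta/2$, so $q\le C_\delta(1+A(t))=o(\omega(t)^p)$ by \eqref{stiff}. Thus $W/\omega\to1$ as $t\downarrow a$, uniformly outside a null set.

By Lemma \ref{feet}(b), there is then $t_1>a$, independent of $y$, such that no component of $\cO_y$ has its lower endpoint in $(a,t_1)$. Since $\cO_y$ has full measure, it contains $(a,t_1)$. Lemma \ref{feet}(a) gives $\lambda(t,y)=\int_a^t(1/W-1/\omega)\,ds$. By \eqref{convex}, uniformly for a.e.\ $y\in B_{1-\delta}$,
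\begin{equation}\label{lead}
\int_a^tq(s,y)\,d\sigma(s)\le\lambda(t,y)\le(1+o(1))\int_a^tq(s,y)\,d\sigma(s)\qquad\text{as }t\downarrow a .
\end{equation}

\emph{Step 2: there is $C_0$ such that $\lambda_0(t)\le C_0\sigma(t)$ for $t$ close to $a$.} Take $\delta=\frac12$, and take $t_0$ so close to $a$ that \eqref{lead} holds with the factor $2$ for $t\le t_0$. In \eqref{qbound} we have $d\ge\frac14$, $v\ge\frac34$ and $v-d=|y|+\lambda$. We insert \eqref{qbound} in \eqref{lead} and let $y\to0$. The term containing $|y|$ disappears because $\int A\,d\sigma<\infty$. We obtain, on $(a,t_0)$,
\[
\lambda_0\le2\omega(t_0)^p\sigma+K\lambda_0,\qquad
K\varphi(t):=C_1\int_a^t\int_s^{t_0}\omega(\tau)^{p-1}\varphi(\tau)\,d\tau\,d\sigma(s),
\]
where $C_1$ depends only on $N$. We may assume that $C_1\int_a^{t_0}A\,d\sigma\le\frac12$. Then $K1\le\frac12$, and $K\sigma\le\frac12\sigma$ by Fubini's theorem. Since $K$ preserves order and $\lambda_0\le1$, iteration gives $\lambda_0\le4\omega(t_0)^p\sigma+2^{-i}$ for every $i\in\mathbb N$. This proves the claim.

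\emph{Step 3: two estimates of the same volume.} Let
\[
Y(t)=|B_{v(t)}|-|E_t| .
\]
By Lemma \ref{poh} and the inclusions $B_{v-\lambda_0}\subset E_s\subset B_v$, for a.e.\ $s$ close to $a$,
\[
\cH(S_s)\ge\frac{N|E_s|}{v(s)}\ge N|B|\,v(s)^{N-1}-C\lambda_0(s).
\]
The coarea formula and \eqref{convex} then give
\begin{align*}
|B|-|E_t|&\ge\int_a^t\int_{S_s}\frac1w\,ds\\
&\ge|B|\big(1-v(t)^N\big)-C\int_a^t\frac{\lambda_0}\omega\,ds+\int_a^t\Big(\int_{S_s}Q\Big)d\sigma(s).
\end{align*}
By Step 2, $\int_a^t\lambda_0/\omega\le C_0\sigma(t)(1-v(t))=o(\sigma(t))$. Hence
\begin{equation}\label{vol1}
\int_a^t\Big(\int_{S_s}Q\Big)d\sigma(s)\le Y(t)+o(\sigma(t)).
\end{equation}

Now fix $\delta\in(0,1)$, and let $t$ be so close to $a$ that $B_{1-\delta}\subset E_t$. For $r<1-\delta$ and $|\theta|=1$, the set $E_t$ contains the points $s\theta$ with $0\le s<r+d(t,r\theta)=v(t)-\lambda(t,r\theta)$. Therefore
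\[
Y(t)\le\int_{\mathbb S^{N-1}}\lambda(t,r\theta)\,d\theta .
\]
We multiply by $r^{N-1}$, integrate over $(0,1-\delta)$ and use \eqref{lead}. This gives
\begin{equation}\label{vol2}
\frac{(1-\delta)^N}N\,Y(t)\le(1+o(1))X(t),\qquad X(t):=\int_a^t\int_{B_{1-\delta}}q(s,y)\,dy\,d\sigma(s).
\end{equation}
By \eqref{lead} and Step 2 we also have $X(t)\le C_0|B|\sigma(t)$, where $C_0$ does not depend on $\delta$.

\emph{Step 4: conclusion.} By the first identity of Lemma \ref{poh}, the right-hand side of \eqref{HKineq} does not change if we subtract $\omega(t)^p$ from both $W^p$ and $w^p$. So for a.e.\ $s$ close to $a$,
\[
\cD(s)\le-\frac1N\int_{S_s}Q\,x\cdot n-\int_{E_s}q(s,y)\,dy\le\frac1N\int_{S_s}Q-\int_{B_{1-\delta}}q(s,y)\,dy .
\]
We integrate over $(a,t)$ with respect to $d\sigma$. Since $\cD$ is nonincreasing, \eqref{vol1} and \eqref{vol2} yield
\[
\cD(t)\,\sigma(t)\le\big((1-\delta)^{-N}-1\big)C_0|B|\,\sigma(t)+o(\sigma(t)).
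\]
Divide by $\sigma(t)$, let $t\downarrow a$, and then let $\delta\downarrow0$. We get $\cD(a+)=0$, and so $\cD\equiv0$.
\end{proof}

Under $(H_1)$ we use the following facts on continuous Steiner symmetrization, due to Brock \cite{Brock}. Let $u\ge0$ be Lipschitz in $\R^N$ and vanish outside $B$. For each direction there is a family $(u^s)_{s\ge0}$ of Lipschitz functions, vanishing outside $B$ and equimeasurable with $u$, such that
\[
|u^s-u|\le Cs,\qquad\int|\nabla u^s|^p\le\int|\nabla u|^p .
\]
Suppose in addition that $u$ is of class $C^1$ in $\{0<u<\max u\}$, and that $\int|\nabla u|^p-\int|\nabla u^s|^p=o(s)$ as $s\downarrow0$ for every direction. Then $u$ is locally radial \cite[Theorems 6.1 and 6.2]{Brock}.

\begin{prop}\label{H1}
Under $(H_1)$, $u$ is locally radial.
\end{prop}

\begin{proof}
We may take $a=0$. By Lemma \ref{profiles} and Proposition \ref{grad}, the extension of $u$ by zero is Lipschitz. Testing the equation with $\zeta_i=\min\{1,(i(1-|x|)-1)^+\}$ gives $\int g(u)\zeta_i\le C$ for all $i$. As $g(u)$ is bounded below, $g(u)\in L^1(B)$. Hence the Lipschitz function $u^s-u$ is an admissible test function, and by convexity
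\[
\int_Bg(u)(u^s-u)\le\frac1p\int_B\big(|\nabla u^s|^p-|\nabla u|^p\big)\le0 .
\]
It remains to show that the left-hand side is $o(s)$. Let $h$ be continuous on $[0,M]$, with primitive $\tilde h$. By equimeasurability and the bound $|u^s-u|\le Cs$,
\[
0=\int_B\big(\tilde h(u^s)-\tilde h(u)\big)=\int_Bh(u)(u^s-u)+o(s).
\]
Therefore
\[
\limsup_{s\downarrow0}\frac1s\Big|\int_Bg(u)(u^s-u)\Big|\le C\int_B|g(u)-h(u)| .
\]
The last integral can be made arbitrarily small, because continuous functions are dense in $L^1$ of the image of Lebesgue measure under $u$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{serrin}}\label{sProof}

\begin{lem}\label{outer}
Let $u$ be a locally radial solution of \eqref{P} in a bounded domain $\Omega$, and let $g\ge0$ in $(a,t_0)$. Then $\Omega$ is a ball, and every component of $\Omega^*$ that meets $\{u<t_0\}$ has $\partial\Omega$ as its outer sphere.
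\end{lem}

\begin{proof}
Such components exist, since $u$ is not constant on any component of $\{u<t_0\}$ that reaches $\partial\Omega$. Let $\{r_1<|x-c|<r_2\}$ be one of them. The function $r^{N-1}|\phi'(r)|^{p-1}$ is nondecreasing where $\phi<t_0$. So $w$ is bounded away from zero near the outer sphere. A point of that sphere lying in $\Omega$ would then belong to the component, which is impossible. Thus $\partial B_{r_2}(c)\subset\partial\Omega$. Since $B_{r_2}(c)\subset\Omega$ and $\Omega$ is connected, $\Omega=B_{r_2}(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{rigid}, \ref{H2} and \ref{H1}, $u$ is locally radial. If $g\ge0$, Lemma \ref{outer} shows that $\Omega^*$ is a single annulus $\{r_1<|x|<1\}$. Then $u=M$ in $\overline B_{r_1}$, and (i) follows.

In case (ii), Lemma \ref{outer} again gives a component $\{r_1<|x|<1\}$ of $\Omega^*$. Suppose that $r_1>0$. Then $\nabla u=0$ and $u=s_1:=\phi(r_1+)$ on $\partial B_{r_1}$. We use V\'azquez's maximum principle \cite{Vaz}. It states that a $C^1$ function $\psi\ge0$ with $\Delta_p\psi\le C\psi^{p-1}$ in a domain either vanishes identically or is positive. In the second case its gradient is nonzero at every boundary zero where an interior ball touches.

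If $g(s_1)\le0$, take $\psi=s_1-u>0$ just outside $\partial B_{r_1}$. There $\Delta_p\psi=g(u)\le C\psi\le C\psi^{p-1}$, because $\psi$ is small and $p\le2$. If $g(s_1)>0$, take $\psi=u-s_1\ge0$ just inside $\partial B_{r_1}$, where $\Delta_p\psi<0$. In both cases $\nabla u\ne0$ on $\partial B_{r_1}$, a contradiction. Hence $r_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{serrin}]
Let $\varepsilon(t)$ be the oscillation of $w^p$ on $\{u=t\}$. Choose $c>0$ and $t_0\in(a,M)$ such that $g(t)\ge0$, $\varepsilon(t)\le c$ and $w^p\ge2c$ on $\{u=t\}$, for all $t\le t_0$. Fix $y\in E_{t_0}$ for which \eqref{ode1} holds, and put $f(t)=W(t,y)^p$. Then $(a,t_0)\subset\cO_y$, and $w^p\ge f-c\ge f/2$ on $S_t$.

We first bound the area of $S_t$ for $t<t_0$. The flux
\[
I(t)=\int_{S_t}w^{p-1}=\int_{E_t}g(u)
\]
is positive and locally absolutely continuous, and
\[
-I'=g\int_{S_t}\frac1w\le\frac{g\,I}{f-c}.
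\]
At the feet of $(t,y)$ we have $H\le(N-1)/d(t_0,y)$. So \eqref{ode1} gives, in the sense of measures,
\[
\frac g{f-c}\le-\frac1{p'}\big(\log(f-c)\big)'+\frac CW .
\]
By Lemma \ref{feet}(a), $\int_a^{t_0}dt/W$ does not exceed the diameter of $\Omega$. Integrating, we find $I\le C(f-c)^{1/p'}$ for a.e.\ $t$ close to $a$. Since $w^{p-1}\ge(f-c)^{1/p'}$ on $S_t$, it follows that $\cH(S_t)\le C$.

Now subtract $f(t)$ from both $W^p$ and $w^p$ in \eqref{HKineq}, which is allowed by Lemma \ref{poh}. For a.e.\ $t$ close to $a$ we obtain
\[
p'\,\cD(t)\le\varepsilon(t)\Big(|\Omega|+\frac1N\sup_\Omega|x|\;\cH(S_t)\Big)\le C\varepsilon(t).
\]
Since $\varepsilon(t)\to0$, we have $\cD\equiv0$. By Proposition \ref{rigid}, $u$ is locally radial, and by Lemma \ref{outer}, $\Omega$ is a ball.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AX} B. Andrews, C. Xiong, Gradient estimates via two-point functions for elliptic equations on manifolds, \emph{Adv. Math.} 349 (2019), 1151--1197.

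\bibitem{BQ} D. Bakry, Z. Qian, Some new results on eigenvectors via dimension, diameter, and Ricci curvature, \emph{Adv. Math.} 155 (2000), 98--153.

\bibitem{Bis} S. Biswas, Symmetry and approximate symmetry for solutions of mixed local-nonlocal singular equations, arXiv:2602.19054.

\bibitem{Brock} F. Brock, Continuous rearrangement and symmetry of solutions of elliptic problems, \emph{Proc. Indian Acad. Sci. Math. Sci.} 110 (2000), 157--204.

\bibitem{CaDe} A. Canino, M. Degiovanni, A variational approach to a class of singular semilinear elliptic equations, \emph{J. Convex Anal.} 11 (2004), 147--162.

\bibitem{CGS} A. Canino, M. Grandinetti, B. Sciunzi, Symmetry of solutions of some semilinear elliptic equations with singular nonlinearities, \emph{J. Differential Equations} 255 (2013), 4437--4447.

\bibitem{CMS} A. Canino, L. Montoro, B. Sciunzi, The moving plane method for singular semilinear elliptic problems, \emph{Nonlinear Anal.} 156 (2017), 61--69.

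\bibitem{CEG} C. Cort\'azar, M. Elgueta, J. Garc\'ia-Meli\'an, Symmetry of large solutions for semilinear elliptic equations in a ball, arXiv:1704.02127.

\bibitem{CoDu} O. Costin, L. Dupaigne, Boundary blow-up solutions in the unit ball: asymptotics, uniqueness and symmetry, \emph{J. Differential Equations} 249 (2010), 931--964.

\bibitem{DP} L. Damascelli, F. Pacella, Monotonicity and symmetry of solutions of $p$-Laplace equations, $1<p<2$, via the moving plane method, \emph{Ann. Scuola Norm. Sup. Pisa} 26 (1998), 689--707.

\bibitem{DS} L. Damascelli, B. Sciunzi, Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations, \emph{J. Differential Equations} 206 (2004), 483--515.

\bibitem{DiB} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 7 (1983), 827--850.

\bibitem{ES} F. Esposito, B. Sciunzi, On the H\"opf boundary lemma for quasilinear problems involving singular nonlinearities and applications, \emph{J. Funct. Anal.} 278 (2020), 108346.

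\bibitem{GL} N. Garofalo, J. L. Lewis, A symmetry result related to some overdetermined boundary value problems, \emph{Amer. J. Math.} 111 (1989), 9--33.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry and related properties via the maximum principle, \emph{Comm. Math. Phys.} 68 (1979), 209--243.

\bibitem{HK} E. Heintze, H. Karcher, A general comparison theorem with applications to volume estimates for submanifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978), 451--470.

\bibitem{KP} S. Kesavan, F. Pacella, Symmetry of positive solutions of a quasilinear elliptic equation via isoperimetric inequalities, \emph{Appl. Anal.} 54 (1994), 27--37.

\bibitem{Kro} P. Kr\"oger, On the spectral gap for compact manifolds, \emph{J. Differential Geom.} 36 (1992), 315--330.

\bibitem{LM} A. C. Lazer, P. J. McKenna, On a singular nonlinear elliptic boundary-value problem, \emph{Proc. Amer. Math. Soc.} 111 (1991), 721--730.

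\bibitem{Lions} P.-L. Lions, Two geometrical properties of solutions of semilinear problems, \emph{Appl. Anal.} 12 (1981), 267--272.

\bibitem{MM} M. Marcus, V. J. Mizel, Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems, \emph{Bull. Amer. Math. Soc.} 79 (1973), 790--795.

\bibitem{Mod} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 679--684.

\bibitem{MR} S. Montiel, A. Ros, Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures, in \emph{Differential Geometry}, Pitman Monogr. Surveys Pure Appl. Math. 52, Longman, 1991, 279--296.

\bibitem{PV} A. Porretta, L. V\'eron, Symmetry of large solutions of nonlinear elliptic equations in a ball, \emph{J. Funct. Anal.} 236 (2006), 581--591.

\bibitem{Serra} J. Serra, Radial symmetry of solutions to diffusion equations with discontinuous nonlinearities, \emph{J. Differential Equations} 254 (2013), 1893--1902.

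\bibitem{Serrin} J. Serrin, A symmetry problem in potential theory, \emph{Arch. Rational Mech. Anal.} 43 (1971), 304--318.

\bibitem{Tol} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{J. Differential Equations} 51 (1984), 126--150.

\bibitem{Vaz} J. L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations, \emph{Appl. Math. Optim.} 12 (1984), 191--202.

\end{thebibliography}

\end{document}
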